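# Constant-gap quantum separability needs quasipolynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a density matrix on $\mathbb C^d\otimes\mathbb C^d$, can one decide in polynomial time whether it is separable or at constant trace distance from every separable state? We show that one cannot, assuming the Exponential Time Hypothesis (ETH). The problem needs time $d^{(\log d)^{1-o(1)}}$, even if the distance is $0.99$ and is witnessed by local measurements. Hence the Brandão–Christandl–Yard algorithm for the one-way LOCC norm is essentially optimal. Under Gap-ETH, five standard entanglement measures cannot be approximated in polynomial time to any additive error $o(\log d)$. We also show that separability with an inverse-polynomial gap is NP-hard under many-one reductions, answering a question of Ioannou.

## 1. Introduction

Let $\mathrm{Sep}$ be the convex hull of the pure product states on $\mathbb C^d\otimes\mathbb C^d$. In the *separability problem* with gap $\varepsilon$, the input is a density matrix $\rho$ with rational entries. It is promised to lie either in $\mathrm{Sep}$ or at distance at least $\varepsilon$ from $\mathrm{Sep}$, and the task is to decide which.

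### Previous results

*Small gaps.* Gurvits [Gur03] proved NP-hardness for exponentially small gaps, and Gharibian [Gha10] for $\varepsilon=1/\mathrm{poly}(d)$. Both use Turing reductions, and Ioannou [Ioa07, §2.2.6] asked for a many-one reduction. Huang [Hua14] deduced that the standard entanglement measures are NP-hard to compute to inverse-polynomial accuracy.

*Algorithms for constant gaps.* Brandão, Christandl and Yard [BCY11] gave an $\exp(O(\varepsilon^{-2}\log^2 d))$-time algorithm for the Euclidean and one-way LOCC norms. Malavolta [Mal26] recently obtained randomized polynomial time for the Euclidean norm. For the trace norm, Jeronimo, Wu and Xu [JWX26] obtained time $\exp(\tilde O(\sqrt d/\varepsilon))$.

*Hardness for constant gaps.* The known results concern the dual problem of maximizing $\operatorname{tr}(M\sigma)$ over $\sigma\in\mathrm{Sep}$. Harrow and Montanaro [HM13] proved that it needs quasipolynomial time under ETH. Natarajan and Zhang [NZ23] extended this to operators $M$ implemented by local measurements.

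Harrow and Montanaro also deduced that membership is hard for any *convex* set that approximates $\mathrm{Sep}$ within a small constant. This does not settle the separability problem. An algorithm for a promise problem may answer arbitrarily inside the gap, so the set it accepts need not be convex. Without convexity, the reduction from optimization to membership loses a factor $\mathrm{poly}(d)$ in accuracy. To my knowledge, no superpolynomial lower bound for general algorithms was known at constant gap under a standard hypothesis.

### New results

In a *local test*, Alice and Bob use shared randomness to choose measurements of their own systems. They do not communicate. A referee sees the randomness and the outcomes, and accepts or rejects. We identify a test with its acceptance operator $M$ and put

$$\operatorname{gap}(\rho)=\sup_{M\text{ local test}}\Big[\operatorname{tr}(M\rho)-\max_{\sigma\in \mathrm{Sep}}\operatorname{tr}(M\sigma)\Big].$$

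Then

$$\operatorname{gap}(\rho)\le \min_{\sigma\in\mathrm{Sep}}\tfrac12\|\rho-\sigma\|_{\text{1-LOCC}}\le\min_{\sigma\in\mathrm{Sep}}\tfrac12\|\rho-\sigma\|_1\le1 .$$

Logarithms are in base 2. All our hard instances have entries of $\mathrm{polylog}(d)$ bits.

**Theorem 1.** Fix any $\varepsilon\in(0,1)$, and consider the problem of distinguishing $\rho\in\mathrm{Sep}$ from $\operatorname{gap}(\rho)\ge\varepsilon$.

1. Under ETH, it cannot be solved in time $\exp\big(O(\log^2 d/(\log\log d)^{C})\big)$, where $C$ is an absolute constant.
2. Under Gap-ETH, it cannot be solved in time $\exp\big(o(\log^2 d/(\log\log d)^{2})\big)$.

The same bounds follow for the trace norm and the one-way LOCC norm. For the latter, they match the exponent of [BCY11] up to powers of $\log\log d$. They also show that the polynomial running time of [Mal26] extends to neither norm, assuming randomized ETH.

**Theorem 2.** Let $E$ be the entanglement of formation, the entanglement cost, the squashed entanglement, the relative entropy of entanglement, or the regularization of the last.

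1. Under ETH, no polynomial-time algorithm approximates $E$ to additive error $\log d/(\log\log d)^C$.
2. Under Gap-ETH, there is $c'>0$ such that, for every sufficiently large constant $r$, one cannot distinguish $\rho\in\mathrm{Sep}$ from $E(\rho)\ge(\log d)/r$ in time $O(d^{c'r/\log^2r})$. In particular, no polynomial-time algorithm approximates $E$ to additive error $o(\log d)$.

All five measures lie in $[0,\log d]$. For squashed entanglement, the exponent in part 2 is optimal up to the factor $\log^2 r$. Indeed, a $j$-extendible state has squashed entanglement at most $(\log d)/j$, so the symmetric-extension program of [BCY11] solves that problem in time $d^{O(r)}$.

**Theorem 3.** For every fixed $b>0$, distinguishing $\rho\in\mathrm{Sep}$ from $\operatorname{gap}(\rho)\ge d^{-b}$ is NP-hard under polynomial-time many-one reductions.

### Method and credit

The approach comes from the work of Bhaskar, Cheng, Ko and Swamy [BCKS16] on signaling in Bayesian games. Their problem is to decompose a given prior into a mixture of posteriors. They derive its hardness from the dual problem, which concerns a single posterior. Their generic transfer also loses a polynomial factor. To get a constant gap, they build on [Dug14] and arrange that the *known* prior is essentially an average of *hidden* solutions, namely planted cliques.

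Separability is a decomposition problem of the same kind, with product states in place of posteriors. We encode satisfying assignments as product states and randomize them so that their average can be computed without knowing any assignment. If the formula is unsatisfiable, the same computation still produces a valid state. We prove that this state is far from separable by a dual certificate, which only has to be checked on single product states.

To obtain worst-case hardness, we replace random planting by secret sharing. The gadget in Section 3 is in the style of zero-knowledge PCPs and private circuits [DFKNS92, KPT97, ISW03]. Feige and Kilian [FK98] used simulatability in a similar way for the chromatic number, as did Broadbent and Grilo [BG20] for consistency of local density matrices. The $\sqrt n$ scale is the birthday effect of [ABDFS09]. Phase averaging is familiar from the study of diagonal symmetric states [Yu16]. Our sequential test uses the fact that conditioning on local outcomes preserves separability, as in [Pia09].

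## 2. Hypotheses and the main reduction

In the problem $\mathrm{GapSAT}(\eta,\Delta)$, the input is a CNF formula $\Phi$ with $n$ clauses. Each clause has three literals, with repetition allowed, and each variable has between $1$ and $\Delta$ occurrences. Either $\Phi$ is satisfiable, or it is *$\eta$-unsatisfiable*, meaning that every assignment falsifies at least $\eta n$ clauses.

Each of the following standard statements holds for suitable constants $\eta>0$ and $\Delta$. The bound on occurrences comes from the linear-size reduction of [PY91].

- **(H1)** GapSAT is NP-hard under many-one reductions. This is the PCP theorem.
- **(H2)** Under ETH, there is a constant $a_0>0$ such that GapSAT has no $2^{O(n/\log^{a_0}n)}$-time algorithm. This follows from sparsification [IPZ01] and PCPs of size $n\,\mathrm{polylog}\,n$ [Din07].
- **(H3)** Under Gap-ETH [Din16, MR17], there is $\delta_0>0$ such that GapSAT has no $O(2^{\delta_0n})$-time algorithm.

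Our reductions are deterministic, so the randomized versions of the hypotheses give the same bounds against randomized algorithms. From now on, constants may depend on $\eta$ and $\Delta$.

**Theorem 4 (main reduction).** There are a constant $c>0$ and a deterministic algorithm with the following properties. Its input is a GapSAT instance $\Phi$ and integers $1\le k_A,k_B\le n$. Put

$$\ell_A=k_A\log\frac{2n}{k_A},\qquad \ell_B=k_B\log\frac{2n}{k_B},\qquad h=\frac{c\,k_Ak_B}{n}.$$

In time $2^{O(\ell_A+\ell_B)}$, it outputs a rational density matrix $\rho$ with local dimensions $2^{O(\ell_A)}$ and $2^{O(\ell_B)}$, and entries of $O((k_A+k_B)\log 2n)$ bits, such that:

1. If $\Phi$ is satisfiable, then $\rho$ is separable.
2. If $\Phi$ is $\eta$-unsatisfiable, then some local test $M$ satisfies
$$\operatorname{tr}(M\rho)\ge1-\tfrac12 2^{-h}-2^{-k_A}-2^{-k_B},\qquad \max_{\sigma\in\mathrm{Sep}}\operatorname{tr}(M\sigma)\le\tfrac12 2^{-h}.$$

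Sections 3–6 prove this theorem from scratch. By concavity, $k\log(2n/k)\ge\log 2n$ for $1\le k\le n$. Factors $\mathrm{poly}(n)$ are therefore absorbed in the running time.

## 3. A constraint system with computable marginals

A *constraint system* has a set $V$ of positions, an alphabet $\Sigma_v$ for each $v\in V$, and a list $\mathcal C$ of constraints. Each constraint involves two distinct positions and forbids some pairs of labels. The positions are partitioned into *blocks* $V_1,\dots,V_N$. A set $S\subseteq V$ is *admissible* if it contains at most two positions from each block.

**Lemma 5.** There are constants $K\ge1$ and $\zeta\in(0,1]$ for which the following holds. From $\Phi$ one can construct, in polynomial time, a constraint system with $n\le N\le4n$ and $|\mathcal C|\ge n$. Blocks and alphabets have size at most $K$, and each block meets at most $K$ constraints. For each admissible $S$ there is a distribution $p_S$ on labellings of $S$, and:

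- **(a)** $p_S$ is computable from $\Phi$ and $S$ in time $2^{O(|S|)}\mathrm{poly}(n)$. Its probabilities are dyadic rationals with $O(|S|)$ bits.
- **(b)** Every labelling in the support of $p_S$ satisfies all constraints contained in $S$.
- **(c)** If $\Phi$ is satisfiable, a single distribution $\mu$ on labellings of $V$ has marginal $p_S$ on every admissible $S$.
- **(d)** If $\Phi$ is $\eta$-unsatisfiable, every labelling of $V$ violates at least $\zeta|\mathcal C|$ constraints.

*Proof.* Arithmetic on labels is in $\mathbb F_2$. Let $L=2\Delta+3$ and $J=[L]^3$.

*Construction.* Each Boolean variable $x$ has a block of $L$ positions. They hold bits $s_{x,1},\dots,s_{x,L}$, called *shares*, which represent the value $x=\sum_l s_{x,l}$.

Consider a clause with variables $x_1,x_2,x_3$. Choose bits $b_1,b_2,b_3$ so that its $\nu$-th literal is false exactly when $x_\nu+b_\nu=1$. For $j=(j_1,j_2,j_3)\in J$, put

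$$z_j(s)=\prod_{\nu=1}^3(s_{x_\nu,j_\nu}+b_\nu).$$

Since $L$ is odd,

$$\sum_{j\in J}z_j(s)=\prod_{\nu=1}^3(x_\nu+b_\nu).\tag{1}$$

The clause is satisfied exactly when this sum is zero.

The block of the clause describes a $J\times3$ matrix whose row sums should be $z_j(s)$ and whose column sums should be zero. It has two kinds of positions.

- For $j\in J$, position $\mathrm{row}(j)$ holds a pair $(t,r)\in\mathbb F_2^3\times\mathbb F_2^3$ satisfying $r_1+r_2+r_3=\prod_\nu(t_\nu+b_\nu)$.
- For $g\in[3]$, position $\mathrm{col}(g)$ holds a vector $y\in\mathbb F_2^J$ satisfying $\sum_jy_j=0$.

Each $\mathrm{row}(j)$ takes part in six constraints. Three require $t_\nu=s_{x_\nu,j_\nu}$, and we say that the row *reads* these shares. The other three require $r_g$ to equal entry $j$ of $\mathrm{col}(g)$. Thus $|\mathcal C|=6L^3n$, and the size bounds hold for some $K$ depending only on $\Delta$.

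*Proof of (d).* Given a labelling, define each $x$ as the sum of its shares. Suppose all constraints of a clause hold. Summing its matrix by rows and by columns shows that (1) vanishes, so the clause is satisfied. Hence at least $\eta n$ constraints are violated. Take $\zeta=\eta/(6L^3)$.

*Definition of $p_S$.* For $z\in\mathbb F_2^J$ with sum zero, let $\mathcal R(z)$ be the set of $J\times 3$ matrices with row sums $z$ and column sums zero. This is a nonempty affine space, since it contains the matrix with columns $z,0,0$.

Choose all shares $s$ independently and uniformly. For each clause, let $j^*$ be the first index with $\mathrm{row}(j^*)\notin S$. Change coordinate $j^*$ of $z(s)$, if necessary, to obtain a vector $z'$ with sum zero. Choose a uniform matrix in $\mathcal R(z')$, independently for each clause. Label the positions in $S$ using these shares and matrices, and let $p_S$ be the resulting law.

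The labels lie in their alphabets because $\mathrm{row}(j^*)\notin S$. They are mutually consistent, which gives (b). They depend on only $O(|S|)$ random bits, which gives (a) by enumeration.

*Proof of (c).* Fix a satisfying assignment. Choose the shares uniformly, subject to their representing this assignment. For each clause, independently choose a uniform matrix in $\mathcal R(z(s))$, which is possible by (1). Let $\mu$ be the law of the resulting labelling.

Fix an admissible $S$ and a clause. Suppose $z$ and $z'$ both have sum zero and agree on the rows in $S$. One of the three columns is not in $S$. Adding $z+z'$ to that column is a bijection $\mathcal R(z)\to\mathcal R(z')$ that changes no row or column in $S$. So the joint law of the rows and columns in $S$ depends only on those $z_j$ with $\mathrm{row}(j)\in S$.

Call a share *exposed* if it lies in $S$ or is read by a row in $S$. By the previous paragraph, the conditional law of the labels on $S$, given all shares, is the same function of the exposed shares in the two experiments. Each variable has at most $2+2\Delta<L$ exposed shares. The exposed shares are therefore independent uniform bits in both experiments. ∎

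## 4. The state

Set

$$\delta=\zeta/16,\qquad c_0=\delta/(8K).$$

Let $\alpha,\beta>0$ satisfy $\alpha^2,\beta^2\le c_0$, and write $\lambda=\alpha\beta$.

For block $i$, let $\mathcal H_i$ have an orthonormal basis consisting of a vacuum vector $|0\rangle$ and the vectors $|v,a\rangle$ with $v\in V_i$ and $a\in\Sigma_v$. Alice and Bob each hold a copy of $\bigotimes_i\mathcal H_i$. We reduce the dimension in Section 6.

A *pattern* is a tuple $T=(T_1,\dots,T_N)$, where $T_i$ is a multiset of at most two positions of $V_i$. The set $S(T)$ of positions appearing in $T$ is admissible. For a labelling $f$ of $S(T)$, write $|\hat v\rangle=|v,f_v\rangle$. Define $\varphi_i(T_i,f)\in\mathcal H_i\otimes\mathcal H_i$ as follows.

| $T_i$ | $\varphi_i(T_i,f)$ | squared norm |
|---|---|---|
| $\varnothing$ | $\lvert0\rangle\lvert0\rangle$ | $1$ |
| $\{v\}$ | $\alpha\lvert\hat v\rangle\lvert0\rangle+\beta\lvert0\rangle\lvert\hat v\rangle$ | $\alpha^2+\beta^2$ |
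| $\{v,v\}$ | $\lambda\lvert\hat v\rangle\lvert\hat v\rangle$ | $\lambda^2$ |
| $\{v,w\}$, $v\ne w$ | $\lambda(\lvert\hat v\rangle\lvert\hat w\rangle+\lvert\hat w\rangle\lvert\hat v\rangle)$ | $2\lambda^2$ |

The squared norms do not depend on $f$. With $q_i=|V_i|$, their sum over all choices of $T_i$ is

$$\kappa_i^{-1}:=(1+q_i\alpha^2)(1+q_i\beta^2).$$

Put $\varphi(T,f)=\bigotimes_i\varphi_i(T_i,f)$ and $\kappa=\prod_i\kappa_i$, and define

$$\rho_0=\kappa\sum_T\ \mathbb E_{f\sim p_{S(T)}}\,|\varphi(T,f)\rangle\langle\varphi(T,f)|.\tag{2}$$

This is a density matrix for every $\Phi$, because it is produced by the following procedure.

> **Preparation.** Choose the $T_i$ independently, each with probability $\kappa_i$ times the squared norm in the table. Choose $f\sim p_{S(T)}$. Prepare the normalized vector $\varphi(T,f)$.

**Lemma 6.** If $\Phi$ is satisfiable, then $\rho_0$ is separable.

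*Proof.* For a labelling $f$ of $V$ and phases $\theta\in[0,2\pi)^V$, let

$$\psi_\alpha(f,\theta)=\bigotimes_i\Big(|0\rangle+\alpha\sum_{v\in V_i}e^{\mathrm i\theta_v}|v,f_v\rangle\Big).$$

Let $T(v)$ be the multiplicity of $v$ in $T$. Expanding the product gives

$$\psi_\alpha(f,\theta)\otimes\psi_\beta(f,\theta)=\sum_Te^{\mathrm i\sum_vT(v)\theta_v}\,\varphi(T,f|_{S(T)}).$$

Distinct patterns have distinct multiplicity vectors, so averaging over uniform $\theta$ removes all cross terms. Lemma 5(c) then gives

$$\rho_0=\kappa\,\mathbb E_{f\sim\mu}\,\mathbb E_\theta\ |\psi_\alpha\rangle\langle\psi_\alpha|\otimes|\psi_\beta\rangle\langle\psi_\beta|.$$

This is a mixture of product states. ∎

## 5. A local test for unsatisfiable formulas

Throughout this section, $\Phi$ is $\eta$-unsatisfiable.

**Proposition 7.** There is a constant $c_1>0$, independent of $n$, $\alpha$ and $\beta$, such that some local test $M$ satisfies

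$$\operatorname{tr}(M\rho_0)\ge1-\tfrac122^{-c_1\lambda^2n},\qquad \max_{\sigma\in\mathrm{Sep}}\operatorname{tr}(M\sigma)\le\tfrac122^{-c_1\lambda^2n}.$$

### 5.1 The dual certificate

For a position $v$ and a label $a\in\Sigma_v$, define the following operators on the block of $v$. They act as the identity on all other blocks.

$$P_{va}=|v,a\rangle\langle v,a|,\qquad P_v=\sum_aP_{va},$$

$$X_{va}=|0\rangle\langle v,a|+|v,a\rangle\langle0|,\qquad Y_{va}=-\mathrm i|0\rangle\langle v,a|+\mathrm i|v,a\rangle\langle0|.$$

In the formulas below, $\otimes$ separates Alice from Bob. For a constraint $e$ on positions $v,w$, put

$$\Gamma_e=P_v\otimes P_v+P_w\otimes P_w+\sum_{(a,b)\text{ forbidden by }e}\big(P_{va}\otimes P_{wb}+P_{wb}\otimes P_{va}\big),$$

$$\mathcal O_e=\{X_{ua},Y_{ua}:u\in\{v,w\},\ a\in\Sigma_u\},$$

$$W_e=2\lambda^2I+\Gamma_e-\frac\lambda2\sum_{O\in\mathcal O_e}O\otimes O.$$

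The operator $\Gamma_e$ is a sum of four diagonal projections, so $0\le\Gamma_e\le4I$. Also $|\mathcal O_e|\le4K$.

**Lemma 8.** Let $\sigma=\sigma_A\otimes\sigma_B$ be any product state. If $F\subseteq\mathcal C$ and $|F|\ge(1-\zeta/2)|\mathcal C|$, then

$$\frac1{|F|}\sum_{e\in F}\operatorname{tr}(W_e\sigma)\ge2\delta\lambda^2.$$

The states $\sigma_A$ and $\sigma_B$ may each be entangled across blocks.

*Proof.* Put

$$A_{va}=\operatorname{tr}(P_{va}\sigma_A),\quad B_{va}=\operatorname{tr}(P_{va}\sigma_B),\quad y_{va}=\frac{\sqrt{A_{va}B_{va}}}{\lambda},\quad y_v=\sum_ay_{va}.$$

Choose a random labelling by giving each $v$, independently, the label $a$ with probability $y_{va}/y_v$. If $y_v=0$, use any label. Let $\pi_e$ be the probability that $e$ is violated. We bound the three kinds of terms in $W_e$.

First, the Cauchy–Schwarz inequality gives

$$\operatorname{tr}\big((P_v\otimes P_v)\sigma\big)=\Big(\sum_aA_{va}\Big)\Big(\sum_aB_{va}\Big)\ge\lambda^2y_v^2.$$

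Second, the AM–GM inequality gives $A_{va}B_{wb}+A_{wb}B_{va}\ge2\lambda^2y_{va}y_{wb}$. So the forbidden pairs contribute at least $2\lambda^2y_vy_w\pi_e$.

Third, let $\tau$ be the reduced state of $\sigma_A$ on the block of $v$. Since $\tau$ is positive semidefinite with trace one,

$$\operatorname{tr}(X_{va}\sigma_A)^2+\operatorname{tr}(Y_{va}\sigma_A)^2=4|\langle0|\tau|v,a\rangle|^2\le4A_{va}.$$

The same holds for Bob. By Cauchy–Schwarz,

$$\operatorname{tr}\big((X_{va}\otimes X_{va}+Y_{va}\otimes Y_{va})\sigma\big)\le4\lambda y_{va}.$$

Combining the three bounds,

$$\lambda^{-2}\operatorname{tr}(W_e\sigma)\ge(1-y_v)^2+(1-y_w)^2+2y_vy_w\pi_e\ge\pi_e/4.$$

For the last step, if $y_v,y_w\ge1/2$ then the third term is at least $\pi_e/2$. Otherwise one of the squares is at least $1/4$.

By Lemma 5(d), every labelling violates at least $\zeta|\mathcal C|/2$ constraints of $F$. So the average of $\pi_e$ over $F$ is at least $\zeta/2=8\delta$. ∎

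**Lemma 9.** For every constraint $e$, we have $\operatorname{tr}(\Gamma_e\rho_0)\le2\lambda^2$ and $\operatorname{tr}(W_e\rho_0)\le\delta\lambda^2/2$.

*Proof.* A term $P_{va}\otimes P_{wb}$ or $P_{wb}\otimes P_{va}$ annihilates $\varphi(T,f)$ unless $v,w\in S(T)$, $f_v=a$ and $f_w=b$. By Lemma 5(b), the forbidden pairs therefore contribute zero.

Let $v\in V_i$. Only patterns with $T_i=\{v,v\}$ contribute to $P_v\otimes P_v$, so its expectation is $\kappa_i\lambda^2$. This proves the first bound.

On block $i$, the operator $X_{va}\otimes X_{va}+Y_{va}\otimes Y_{va}$ exchanges $|v,a\rangle|0\rangle$ and $|0\rangle|v,a\rangle$ with a factor $2$. It annihilates all other basis vectors. Only patterns with $T_i=\{v\}$ contribute, and the sum over $a$ has expectation $4\kappa_i\lambda$.

Hence, with $w\in V_{i'}$,

$$\operatorname{tr}(W_e\rho_0)=\lambda^2\big[(1-\kappa_i)+(1-\kappa_{i'})\big]\le2K(\alpha^2+\beta^2)\lambda^2\le\delta\lambda^2/2.\qquad∎$$

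### 5.2 One round

A *round on $e$* produces a real number $\omega$. Toss a shared fair coin.

- **Heads.** Both parties measure the blocks meeting $e$ in the standard basis. The outcomes determine an eigenvalue $g$ of $\Gamma_e$. Set $\omega=2g$.
- **Tails.** Choose a shared uniform $O\in\mathcal O_e$. Both parties measure $O$ projectively, obtaining $o_A,o_B\in\{0,\pm1\}$. Set $\omega=-\lambda|\mathcal O_e|\,o_Ao_B$.

The *score* of the round is $\xi=\omega+(2-\delta)\lambda^2$. Put $R=4K+10$. On any state $\tau$,

$$\mathbb E\,\xi=\operatorname{tr}(W_e\tau)-\delta\lambda^2,\qquad|\xi|\le R.\tag{3}$$

On $\rho_0$, the inequality $g^2\le4g$ and Lemma 9 give

$$\mathbb E\,\omega^2\le8\operatorname{tr}(\Gamma_e\rho_0)+8K^2\lambda^2\le(16+8K^2)\lambda^2.$$

Therefore, on $\rho_0$,

$$\mathbb E\,\xi\le-\delta\lambda^2/2,\qquad\mathbb E\,\xi^2\le2\,\mathbb E\,\omega^2+8\lambda^4\le R^2\lambda^2.\tag{4}$$

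### 5.3 Proof of Proposition 7

Run $m=\lceil\zeta|\mathcal C|/(4K)\rceil$ rounds. In round $j$, choose $e_j$ uniformly among the constraints that meet none of the blocks met by $e_1,\dots,e_{j-1}$. Each round excludes at most $2K$ constraints. So at least $(1-\zeta/2)|\mathcal C|$ constraints are available in every round.

Let $\xi_j$ be the score of round $j$, and put

$$s=\frac{\delta}{8R^2},\qquad Z=\prod_{j=1}^m(1-s\xi_j).$$

Since $|s\xi_j|\le1/2$, every factor is positive. Accept with probability $Z^2/(1+Z^2)$. The choice of measurements depends only on the shared randomness, so this is a local test. Note that

$$\Pr[\text{accept}]\le\tfrac12\mathbb E Z,\qquad\Pr[\text{reject}]\le\tfrac12\mathbb E Z^{-1}.\tag{5}$$

*Separable inputs.* By linearity it suffices to consider a product input. Condition on all random choices and measurement outcomes before round $j$. Only local projections have been applied, so the conditional state is still a product between Alice and Bob. Lemma 8 and (3) give $\mathbb E[\xi_j\mid\text{past}]\ge\delta\lambda^2$. Hence

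$$\mathbb EZ\le(1-s\delta\lambda^2)^m.\tag{6}$$

*The input $\rho_0$.* Fix $e_1,\dots,e_m$. We claim that the scores are independent.

Condition on $(T,f)$ in the Preparation. The state is then a product over blocks, and different rounds use disjoint blocks. So the scores are conditionally independent. Moreover, the conditional law of $\xi_j$ depends only on the $T_i$ for blocks meeting $e_j$, and not on $f$:

- On heads, the forbidden terms vanish by Lemma 5(b). So $g$ is the number of positions $u$ of $e_j$ whose block has pattern $\{u,u\}$.
- On tails, changing $f$ amounts to permuting the labels of each position, in the same way for both parties. This only permutes $\mathcal O_{e_j}$, from which $O$ is drawn uniformly.

The $T_i$ are independent, so the claim follows.

Each $\xi_j$ has the law of a single round on $\rho_0$, and so satisfies (4). Using $(1-u)^{-1}\le1+u+2u^2$ for $|u|\le1/2$, we get

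$$\mathbb E(1-s\xi_j)^{-1}\le1-\frac{s\delta\lambda^2}2+2s^2R^2\lambda^2=1-\frac{s\delta\lambda^2}4.$$

By independence, and then by averaging over $e_1,\dots,e_m$,

$$\mathbb EZ^{-1}\le(1-s\delta\lambda^2/4)^m.\tag{7}$$

Since $m\ge\zeta n/(4K)$, inequalities (5)–(7) prove the proposition with $c_1=s\delta\zeta/(16K)$. ∎

## 6. Reducing the dimension

In a standard basis vector of one party, call a block *occupied* if it is not in the vacuum. Let $\Pi_A$ project onto Alice's basis vectors with at most $k_A$ occupied blocks, and define $\Pi_B$ likewise. Put $\Pi=\Pi_A\otimes\Pi_B$ and

$$\rho=\frac{\Pi\rho_0\Pi}{\operatorname{tr}(\Pi\rho_0)}.$$

The denominator is positive because of the empty pattern. We regard $\rho$ as a state on the ranges of $\Pi_A$ and $\Pi_B$. If $\rho_0$ is separable, then so is $\rho$. Local tests restrict to these subspaces.

**Lemma 10.** Let $1\le k_A,k_B\le n$. Suppose $\alpha$ and $\beta$ are powers of two and are at least $1/\mathrm{poly}(n)$. Then $\rho$ satisfies the bounds on dimension, bit length and computation time in Theorem 4. Moreover,

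$$\tfrac12\|\rho-\rho_0\|_1\le\Big(\frac{4eKn\alpha^2}{k_A}\Big)^{k_A/2}+\Big(\frac{4eKn\beta^2}{k_B}\Big)^{k_B/2},\tag{8}$$

where $e$ now denotes Euler's number.

*Proof.* Alice's dimension is at most

$$\sum_{j\le k_A}\binom NjK^{2j}\le(eNK^2/k_A)^{k_A}=2^{O(\ell_A)},$$

and likewise for Bob.

If $\Pi\varphi(T,f)\ne0$, the nonempty blocks of $T$ are the union of a set of size at most $k_A$ and a set of size at most $k_B$. There are $2^{O(\ell_A+\ell_B)}$ such patterns. For each of them, $|S(T)|\le2(k_A+k_B)$, and $\varphi(T,f)$ has at most $2^{k_A+k_B}$ nonzero coordinates.

By Lemma 5(a), we can add up the projected terms of (2) exactly in the stated time. We omit the factor $\kappa$ and divide by the trace at the end. Before this division, all entries are dyadic rationals with $O((k_A+k_B)\log2n)$ bits. This gives the bound on bit length.

To prove (8), measure Alice's half of $\rho_0$ in the standard basis. Given $(T,f)$, the blocks are independent, and the probability that block $i$ is occupied depends only on $T_i$. So the blocks are occupied independently. By the table, block $i$ is occupied with probability

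$$\kappa_i(q_i\alpha^2+q_i^2\lambda^2)=\frac{q_i\alpha^2}{1+q_i\alpha^2}\le K\alpha^2.$$

The probability that more than $k_A$ blocks are occupied is therefore at most

$$\binom N{k_A}(K\alpha^2)^{k_A}\le(4eKn\alpha^2/k_A)^{k_A}.$$

The same holds for Bob, and $1-\operatorname{tr}(\Pi\rho_0)$ is at most the sum of the two bounds.

A purification of $\rho_0$ has squared overlap $\operatorname{tr}(\Pi\rho_0)$ with its normalized projection, which purifies $\rho$. Hence $\frac12\|\rho-\rho_0\|_1\le\sqrt{1-\operatorname{tr}(\Pi\rho_0)}$, and (8) follows. ∎

**Proof of Theorem 4.** Choose powers of two $\alpha,\beta$ with

$$\frac{c_0k_A}{4n}<\alpha^2\le\frac{c_0k_A}n,\qquad\frac{c_0k_B}{4n}<\beta^2\le\frac{c_0k_B}n,$$

and output $\rho$. Part 1 follows from Lemma 6.

Since $4eKc_0=e\delta/2<1/4$, the right side of (8) is at most $2^{-k_A}+2^{-k_B}$. Also $\lambda^2n\ge c_0^2k_Ak_B/(16n)$. Proposition 7 now gives part 2 with $c=c_1c_0^2/16$. ∎

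## 7. Proofs of Theorems 1–3

We may enlarge the local dimensions by padding $\rho$ with zeros. The test then rejects if either party finds its system outside the original subspace. This preserves both conclusions of Theorem 4. When $k_A=k_B=k$, we may therefore take both dimensions to be $d$, with $\log d=\Theta(k\log(2n/k))$. Throughout, $n$ is sufficiently large.

**Proof of Theorem 1.** Take $k=\lceil C_\varepsilon\sqrt n\rceil$, with $C_\varepsilon$ large enough that $2^{-h}\le(1-\varepsilon)/2$. If $\Phi$ is satisfiable, then $\rho$ is separable. If it is $\eta$-unsatisfiable, then

$$\operatorname{gap}(\rho)\ge1-2^{-h}-2^{1-k}\ge\varepsilon.$$

The reduction takes time $2^{O(\sqrt n\log n)}$, and $\log d=\Theta(\sqrt n\log n)$. Hence

$$\log\log d=\Theta(\log n),\qquad\frac{\log^2d}{(\log\log d)^2}=\Theta(n).$$

Part 1 follows from (H2), with $C=a_0+2$. Part 2 follows from (H3). ∎

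**Proof of Theorem 2.** Define

$$E_\to(\rho)=\inf_{\sigma\in\mathrm{Sep}}\ \sup_{\mathcal M}D\big(\mathcal M(\rho)\,\|\,\mathcal M(\sigma)\big),$$

where $\mathcal M$ ranges over one-way LOCC measurements and $D$ is relative entropy. All five measures vanish on separable states. We use three published inequalities:

- $E_F\ge E_C\ge E_{sq}$ [CW04];
- $E_{sq}\ge\frac12E_\to$ [LW14, Theorem 2];
- $E_R\ge E_R^\infty\ge E_\to$ [Pia09].

Thus $E\ge\frac12E_\to$ in all five cases.

Apply Theorem 4 with $k=\lceil\gamma n\rceil$, where $0<\gamma\le1/2$ and $\gamma^2n\to\infty$. Then $\log d=\Theta(\gamma n\log(1/\gamma))$ and $h\ge c\gamma^2n$.

Suppose $\Phi$ is $\eta$-unsatisfiable. The test accepts $\rho$ with probability $p\ge1/2$, and any separable state with probability $q\le2^{-h-1}$. The relative entropy between these two outcome distributions is at least $p\log(1/q)-1\ge(h-1)/2$. Hence $E(\rho)\ge(h-1)/4\ge h/8$. For a constant $C_1\ge1$ independent of $\gamma$, we obtain

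$$\frac{\log d}{E(\rho)}\le\frac{C_1\log(1/\gamma)}\gamma.\tag{9}$$

For part 1, take $\gamma=\Theta((\log n)^{-a_0-1})$. Then $\log d=o(n/\log^{a_0}n)$ and $\log\log d=\Theta(\log n)$. The right side of (9) is $o((\log\log d)^{a_0+2})$. An estimate of $E$ with the stated error, for $C=a_0+2$, therefore distinguishes the two cases. A polynomial-time estimate would contradict (H2).

For part 2, take a rational $\gamma$ between $C_1(\log r)/r$ and twice that value. For large $r$, we have $\gamma\le1/2$, and the right side of (9) is at most $r$. Also $\log d=O(n\log^2r/r)$. An algorithm with the stated running time would solve GapSAT in time

$$2^{O(n\log^2r/r)}+2^{O(c'n)},$$

where the implied constants do not depend on $r$ or $c'$. For small $c'$ and large $r$, this contradicts (H3).

Finally, a polynomial-time estimate with error $o(\log d)$ would solve this problem for every fixed $r$, with an exponent independent of $r$. This is impossible because $c'r/\log^2r\to\infty$. ∎

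**Proof of Theorem 3.** Start from (H1). In Sections 4–6, take $k_A=k_B=8$, and let $\alpha=\beta$ be a power of two in $(c_0/(2n),\,c_0/n]$. By Lemma 10, $\rho$ is computable in polynomial time and is within trace distance $O(n^{-4})$ of $\rho_0$.

If $\Phi$ is satisfiable, then $\rho$ is separable. Otherwise, since $\lambda^2n=\Theta(n^{-3})$, Proposition 7 gives

$$\operatorname{gap}(\rho)\ge1-2^{-c_1\lambda^2n}-O(n^{-4})=\Omega(n^{-3}).$$

Pad to a polynomial dimension $d\ge n^{4/b}$. Then $\operatorname{gap}(\rho)\ge d^{-b}$. ∎

Ioannou's formulation uses the Euclidean norm and requires yes-instances to lie in the interior of $\mathrm{Sep}$. To meet it, output $(1-n^{-4})\rho+n^{-4}I/d^2$. All unit-trace Hermitian matrices within Euclidean distance $d^{-2}$ of $I/d^2$ are separable [GB02]. So yes-instances now lie at depth at least $n^{-4}d^{-2}$. No-instances remain at Euclidean distance $\Omega(n^{-3}/d)$ from $\mathrm{Sep}$.

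## 8. What remains open

Under ETH, the complexity of constant-gap separability in the one-way LOCC norm is now determined to be $\exp((\log d)^{2\pm o(1)})$. For the trace norm, Theorem 1 rules out polynomial time but does not match the $\exp(\tilde O(\sqrt d))$ upper bound. In particular, we do not prove NP-hardness at constant trace distance. By [BCY11], entanglement witnessed by local tests cannot give such a result unless NP has quasipolynomial-time algorithms.
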